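\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\title{An Asymptotic Formula for Deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13D02; Secondary: 13D07, 13D40, 16E45, 55P62.}
\keywords{Deviations, Poincar\'e series, homotopy Lie algebra, rationally hyperbolic space.}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cone}{cone}
\def\ls{\leqslant}
\def\gs{\geqslant}
\def\ee{\varepsilon}
\def\fm{\mathfrak m}
\def\fa{\mathfrak a}
\def\fz{\mathfrak z}
\def\NN{\mathbb N}
\def\QQ{\mathbb Q}
\def\HH{\mathbf H}
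\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\begin{abstract}
We determine the asymptotic behavior of the deviations of an arbitrary Noetherian local ring $R$ that is not a complete intersection. If $1/\rho$ is the radius of convergence of the Poincar\'e series of the residue field, then $\ee_i(R)\sim b_i\rho^i/i$, where $b_i=\zeta_1^i+\cdots+\zeta_s^i$ for finitely many complex numbers $\zeta_j$ of modulus one, and $b_i$ is bounded away from zero. The Poincar\'e series is not assumed to be rational or to extend beyond its disc of convergence. We obtain a similar formula for the ranks of the individual homotopy groups of every rationally hyperbolic finite complex.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(R,\fm,k)$ be a Noetherian local ring and let $P^R_k(z)=\sum_{i\gs0}\beta_iz^i$, where $\beta_i=\dim_k\Tor_i^R(k,k)$. The deviations $\ee_i=\ee_i(R)$ are defined by
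\begin{equation}\label{product}
P^R_k(z)=\prod_{i=1}^\infty\frac{(1+z^{2i-1})^{\ee_{2i-1}}}{(1-z^{2i})^{\ee_{2i}}}.
\end{equation}
They are the dimensions of the components of the homotopy Lie algebra of $R$. Standard graded algebras are included by localizing at the irrelevant ideal. If $R$ is a complete intersection, then $\ee_i=0$ for $i\gs3$. Otherwise no deviation vanishes (cf.\ \cite{Ha}), and $P_k^R(z)$ has radius of convergence $1/\rho$ with $1<\rho<\infty$ (cf.\ \cite[4.2.3, 8.2.2]{Av98}). In this case $\limsup\ee_i^{1/i}=\rho$ by \cite{Ba}, and there are exponential lower bounds along subsequences (cf.\ \cite{Av84,FT}).

Boocher, D'Al\`i, Grifo, Monta\~no, and Sammartano \cite{BDGMS} obtained the much more precise formula $\ee_i\sim b\rho^i/i$, with $b\in\NN$, for Golod rings and for rings presented by edge ideals of claw-free graphs. Their proofs start from a rational expression for $P^R_k(z)$ and locate its poles. In general no such expression exists (cf.\ \cite{An}), and even the exponential growth of the whole sequence $\{\ee_i\}$ is recorded as unknown in \cite[Section 10]{FH}. The parallel problem in topology concerns the ranks of the homotopy groups of a finite complex. There, F\'elix, Halperin, and Thomas \cite{FHT09} proved that sums of sufficiently many consecutive ranks are of the form $(\rho+o(1))^i$. Lambrechts \cite{La} gave sharper estimates for a class of spaces containing those of category at most two.

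In this paper we prove an asymptotic formula with no hypothesis on the Poincar\'e series. In Theorem \ref{main} we show that for every local ring that is not a complete intersection there are complex numbers $\zeta_1,\ldots,\zeta_s$ of modulus one such that
\[
\ee_i(R)\sim\frac{b_i\rho^i}{i},\qquad b_i=\zeta_1^i+\cdots+\zeta_s^i,\qquad \inf_i b_i>0.
\]
Thus, to first order, the deviations always behave as if $P_k^R(z)$ were rational. The number of $\zeta_j$ equal to $1$ is the order $d$ of growth of $P^R_k(z)$ at $1/\rho$. When $d=1$ we get $\ee_i\sim\rho^i/i$, so the deviations eventually increase (Corollary \ref{simple}). For $d\gs2$ we do not decide whether $b_i$ must be constant. In Theorem \ref{spaces} we prove the corresponding formula for all rationally hyperbolic finite complexes, and there non-constant coefficients do occur.

The main step is to show that the high-degree parts of the homotopy Lie algebra have very little homology in large degrees. We test this on modules built from tensor products of pieces of the resolution of $k$. Averaged tensor products of syzygies were recently used by Lyle \cite[Section 3]{Ly} to bound Betti numbers from below, and our preliminary Proposition \ref{order} uses an iteration of the same kind. Lemma \ref{ideals} adapts an argument of Davenport and Erd\H os on sets of multiples \cite{DE}. Lemma \ref{adjacent} uses the construction of central elements from derivations found in \cite{Iy,Br}.

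\section{Preliminaries}\label{prelim}

Our general reference is \cite{Av98}. From now on $R$ is not a complete intersection, $r=1/\rho$, and $e_i=r^i\ee_i$. The letter $C$ denotes a positive constant depending only on $R$, which may change from line to line. We write $f\lesssim g$ for $f\ls Cg$, and indicate further dependence of the constant by subscripts. The symbol $\preceq$ denotes coefficientwise inequality.

We give a vector of degree $a$ the {\bf weight} $r^a$. Accordingly, for a graded vector space $V$ we set $V(z)=\sum_a\dim_k(V^a)(rz)^a$. For a series $f$ we write $[f]_a$ for the coefficient of $z^a$, and $|f|_T=\sum_{a\in T}|[f]_a|$. We abbreviate $|V(z)|_T$ to $|V|_T$ and $V(1)$ to $|V|$.

The algebra $U=\Ext_R(k,k)$ is the universal enveloping algebra of the homotopy Lie algebra $\pi$, and $\dim_k\pi^i=\ee_i$ (cf.\ \cite[10.2.1]{Av98}). In particular, $U$ is a Hopf algebra. The series $P(z)=U(z)=P^R_k(rz)$ has radius of convergence $1$. Fix an ordered homogeneous basis of $\pi$ and call its elements variables. The ordered monomials in which no odd variable is repeated form a basis of $U$. The associated graded algebra for the filtration by length is polynomial on the even variables and exterior on the odd ones.

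Let $U_m$ be the Hopf subalgebra generated by $\pi^{\gs m}$. It is free over $U_n$ for $n\gs m$. For a complex $X$ of graded left $U_m$-modules set $\HH_m(X)=\bigoplus_p\Tor^{U_m}_p(k,X)$, graded by internal degree. We put
\[
P_m=U_m(z),\qquad G_m=P_m/P_{2m},\qquad h_m=\HH_m(k)(z).
\]
The Euler characteristic of the minimal resolution of $k$ and the spectral sequence of the length filtration give
\begin{equation}\label{majorant}
|[1/P_m]_a|\ls[h_m]_a,\qquad P_m,\ h_m\ \preceq\ \prod_{i\gs m}(1-(rz)^i)^{-\ee_i}.
\end{equation}

\begin{lemma}\label{ideals}
Let $I$ be a homogeneous left ideal of $U$. Then $\delta_I(z)=I(z)/P(z)$ is non-decreasing on $(0,1)$. For every $m$ there is a $U_m$-submodule $I'\subseteq I$, isomorphic to a direct summand of the $U_m$-module $U$, such that
\[
I'(z)/P(z)\gs\delta_I(z_0)-\big(1-1/P_m(z_0)\big)\qquad\text{for }0<z_0\ls z<1.
\]
\end{lemma}

\begin{proof}
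Order the monomials by length, and then lexicographically by exponent vector. The set $\mathcal M$ of leading monomials of homogeneous elements of $I$ is closed under passing to multiples. Give a monomial $w$ the probability $(rz)^{\deg w}/P(z)$, so that $\delta_I(z)$ is the probability of $\mathcal M$. The exponents of the variables are independent geometric or Bernoulli random variables, and they increase stochastically with $z$. Hence the probability of any set closed under multiples is non-decreasing in $z$.

Let $\mathcal M'$ consist of the $w\in\mathcal M$ that involve only variables of degree less than $m$. For each of them choose $f_w\in I$ with leading monomial $w$. The products of monomials of $U_m$ with the $f_w$ have distinct leading monomials. Thus $I'=\sum U_mf_w$ is isomorphic to the summand $\bigoplus_{w\in\mathcal M'}U_mw$ of $U$. Moreover, $I'(z)/P(z)$ is the probability that a monomial lies in $\mathcal M$ after its variables of degree at least $m$ are deleted. This is non-decreasing in $z$, and at $z_0$ the probability that anything is deleted is $1-1/P_m(z_0)$.
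\end{proof}

A {\bf filtration} of an object $X$ of a triangulated category is a finite sequence of morphisms $0=X_0\to\cdots\to X_n=X$, and its {\bf factors} are their cones. Tensor products of $R$-complexes are derived, and $\ell$ denotes length. Let $F$ be the minimal free resolution of $k$, let $K$ be the Koszul complex on a minimal generating set of $\fm$, and let $c$ be the embedding dimension of $R$.

Suppose that $M$ is an $R$-complex whose homology is bounded below and of finite length in each degree. Let $E(M)$ be the graded left $U$-module $\Ext_R(M,k)$. If $L$ is a bounded below complex of finite free modules, then
\begin{equation}\label{length}
\dim_kE(M)^a=\ell H_a(M\otimes F),\qquad
\ell H_a(M\otimes L)\ls\sum_j\rank(L_j)\,\ell H_{a-j}(M).
\end{equation}
If $H(M)$ lies in degrees $[0,c]$, then taking $L=F_{<j}$ shows that
\begin{equation}\label{high}
H_a(M\otimes F)\xrightarrow{\ \cong\ }H_a(M\otimes F_{\gs j})\qquad\text{for }a>j+c.
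\end{equation}
When $\ell H(M)<\infty$, the complex $M$ has a filtration whose factors are $\ell H_a(M)$ copies of $\Sigma^ak$ for each $a$. Consequently $E(M)$ has a filtration by submodules with corresponding factors $(I/J)(-a)$, where $J\subseteq I$ are left ideals of $U$.

\begin{lemma}\label{lipschitz}
Assume that $H(M)$ has finite length and lies in degrees $[0,c]$. Then $g(z)=E(M)(z)/P(z)$ satisfies $g(z)\ls\ell H(M)$ on $(0,1)$, and
\[
|g(z')-g(z)|\lesssim(1-z)\,\ell H(M)\qquad\text{for }1/2\ls z<z'<1.
\]
\end{lemma}

\begin{proof}
The filtration of $M$ gives a spectral sequence of $U$-modules with first page $\Phi=\bigoplus_aU(-a)^{\ell H_a(M)}$. Let $B\subseteq Z\subseteq\Phi$ be the eventual boundaries and the permanent cycles. Set $\varphi=\Phi(z)/P(z)$, $f=Z(z)/P(z)$, and $h=B(z)/P(z)$. These functions take values in $[0,\ell H(M)]$, and $g=f-h$. Both $f$ and $h$ are non-decreasing by Lemma \ref{ideals}, because a submodule of $\Phi$ has a filtration with factors $I(-a)$, $a\gs0$.

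All differentials have degree one, so $f+\lambda h=\varphi$ with $\lambda(z)=(rz)^{-1}$. Therefore
\[
\big(f(z')-f(z)\big)+\lambda(z')\big(h(z')-h(z)\big)=\varphi(z')-\varphi(z)+h(z)\big(\lambda(z)-\lambda(z')\big).
\]
The right side is $O((1-z)\ell H(M))$ and both terms on the left are non-negative. The result follows.
\end{proof}

\section{Tensor Products of Syzygies}\label{tensor}

We first note that $P(1)=\infty$. Indeed, for $j>c$ the homology of $K\otimes F_{\gs j}$ lies in degrees $[j,j+c]$ and has length $O(\beta_j+\cdots+\beta_{j+c})$. If $P(1)$ were finite, then for large $j$ this would give $P\preceq p+qP$ for polynomials $p,q$ with non-negative coefficients, $q(0)=0$, and $q(1)<1$. Then $P\preceq p/(1-q)$ would converge beyond $1$.

For $1/2\ls x<1$ and a non-negative function $g$ on $\NN^t$, define its {\bf average} by
\[
\av{g}=P(x)^{-t}\sum_{\nu\in\NN^t}(rx)^{|\nu|}g(\nu),\qquad|\nu|=\nu_1+\cdots+\nu_t.
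\]
For $t=1$ and every integer $j$ we have $\av{\beta_{\nu+j}}\ls(rx)^{-j}$. Since $P(1)=\infty$, we also have $\av{\beta_{\nu+j}}\to\rho^j$ as $x\to1$. For every $t$ and $\omega\in\NN^t$,
\begin{equation}\label{shift}
r^{|\omega|}\av{g(\nu+\omega)}\ls x^{-|\omega|}\av{g}.
\end{equation}
Set $F^j=\Sigma^{-j}F_{\gs j}$ and $M_\nu=K\otimes F^{\nu_1}\otimes\cdots\otimes F^{\nu_t}$. Let $M_\nu\to M'_\nu$ be the soft truncation that keeps the homology in degrees at most $c$. By \eqref{length},
\begin{equation}\label{size}
\av{\ell H(M'_\nu)}\lesssim(t+1)^c.
\end{equation}
We say that $t$ is {\bf admissible} if $\av{\ell H_a(M_\nu)}\to0$ as $x\to1$ for every $a>c$. Clearly $0$ is admissible. Put $\kappa(z)=E(K)(z)$, a polynomial with constant term $1$.

\begin{prop}\label{order}
There are an admissible integer $d\gs1$ and a real number $\gamma>0$ such that $P(z)\sim\gamma(1-z)^{-d}$ as $z\to1^-$.
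\end{prop}

\begin{proof}
Let $t$ be admissible and set $g_x(z)=\av{E(M'_\nu)(z)}/P(z)$. By \eqref{length}, the averages of $\dim E(M_\nu)^a$ and $\dim E(M'_\nu)^a$ have the same limit for each $a$. Since $M_\nu$ is minimal, \eqref{size} and dominated convergence give
\[
\lim_{x\to1}g_x(z)=g(z):=\frac{\kappa(z)}{(1-z)^tP(z)}\qquad\text{for }0<z<1.
\]
Taking $z=1/2$ we get $2^t\lesssim(t+1)^c$, so only finitely many $t$ are admissible. By Lemma \ref{lipschitz} we have $|g_x(x)-g_x(z)|\lesssim_t1-z$ for $1/2\ls z<x$. Hence $g_x(x)$ and $g(z)$ have a common limit $g_0$ as $x$ and $z$ tend to $1$.

Suppose that $g_0=0$. For $a>c$, \eqref{length} and \eqref{high} give
\[
\ell H_a(M_\nu\otimes F^j)\ls\dim E(M'_\nu)^{j+a}+\sum_{c<i\ls a}\beta_{j+a-i}\,\ell H_i(M_\nu).
\]
Average over $(\nu,j)\in\NN^{t+1}$. The first term contributes at most $(rx)^{-a}g_x(x)$, so all contributions tend to zero and $t+1$ is admissible. Thus $g_0>0$ for the largest admissible integer $d$. Finally, $d\gs1$ because $P(1)=\infty$.
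\end{proof}

We fix this $d$ and record some consequences. The ratio $P(e^{-1/(2m)})/P(e^{-1/m})$ is bounded and every factor of \eqref{product} is increasing. Keeping the factors of degrees in $[m,2m)$, and then using \eqref{majorant}, we obtain
\begin{equation}\label{dyadic}
\sum_{m\ls i<2m}e_i\lesssim1,\qquad |P_m|_{\ls3N}+|h_m|_{\ls3N}\lesssim(N/m)^C\quad\text{for }N\gs m.
\end{equation}
For fixed $\theta>0$ and all large $m$ it follows that
\begin{equation}\label{tails}
|\log G_m(z)|\lesssim_\theta1\quad\text{for }|z|\ls e^{\theta/m},\qquad (P/P_m)(e^{\theta/m})\lesssim_\theta m^d.
\end{equation}
For the last bound, note that between $e^{-1/m}$ and $e^{\theta/m}$ the function $\log(P/P_m)$ changes by $O_\theta(\sum_{i<m}ie_i/m)=O_\theta(1)$.

We now introduce the test modules. Given $l\gs1$, let $W^j=\Sigma^{-j}F_{[j,j+l)}$ and
\[
Y_\nu=E(K\otimes W^{\nu_1}\otimes\cdots\otimes W^{\nu_{d+1}}),\qquad\nu\in\NN^{d+1}.
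\]
The module $Y_\nu$ lies in degrees $[0,(d+1)l+c]$, and $\av{|Y_\nu|}\to\kappa(1)l^{d+1}$ as $x\to1$. The next result says that $Y_\nu$ is close to having a finite free resolution.

\begin{prop}\label{box}
For every $\eta>0$ there is an integer $m_0$ with the following property. Let $N$ be large and $(d+1)l\ls N/8$. In the derived category of graded $U_{m_0}$-modules, each $Y_\nu$ has a filtration with factors $\Sigma^pV$, where $p\ls d+2$ and $V$ is a module of one of two kinds.
\begin{enumerate}
\item A {\bf free factor} is a direct summand of $U(-a)$ with $-2\ls a\ls N/4$.
\item An {\bf error factor} is a module lying in degrees at least $-2$.
\end{enumerate}
For a sequence of values of $x$ tending to $1$, and with $C$ independent of $\eta$,
\[
\Big\langle\sum_{\rm free}r^a\Big\rangle\ls CN,\qquad\Big\langle\sum_{\rm error}|V|_{\ls2N}\Big\rangle\ls\eta N^d.
\]
\end{prop}

\begin{proof}
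Write $\nu=(\mu,j)$ with $\mu\in\NN^d$.

{\it Step 1: the first $d$ tensor factors.} Use the sequences $0\to W^i\to F^i\to\Sigma^lF^{i+l}\to0$. All complexes involved are minimal, so $E$ turns them into short exact sequences. Thus $Y_\nu$ has a filtration with factors
\[
\Sigma^{|\omega|}E(M_{\mu+l\omega}\otimes W^j)(-l|\omega|),\qquad\omega\in\{0,1\}^d.
\]
Replace $M_{\mu+l\omega}$ by $M'_{\mu+l\omega}$, and declare the kernel and cokernel of the induced map to be error factors. Since $d$ is admissible, \eqref{length} and \eqref{shift} show that their average weight in degrees at most $2N$ tends to zero as $x\to1$.

{\it Step 2: the last tensor factor.} Let $M'=M'_\mu$. The complex $M'\otimes F\simeq M'\otimes k$ is a direct sum of suspensions of $k$. Hence $\Phi=E(M'\otimes F)$ is a free $U$-module, with $\dim E(M')^a$ generators in degree $a$. Let $\Phi_j$ be the submodule generated in degrees less than $j$. Set $O_j=E(M'\otimes F_{\gs j})\subseteq\Phi$, and let $\psi_j\colon O_j\to\Phi/\Phi_j$ be the natural map. The composition
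\[
O_{j+l}\longrightarrow O_j\xrightarrow{\ \psi_j\ }\Phi/\Phi_j\longrightarrow\Phi/\Phi_{j+l}
\]
is $\psi_{j+l}$. By the octahedral axiom, $O_j/O_{j+l}=E(M'\otimes W^j)(-j)$ has a filtration with factors
\[
\Sigma^{-1}\cone(\psi_j),\qquad\Phi_{j+l}/\Phi_j,\qquad\cone(\psi_{j+l}).
\]
The middle one supplies free factors. For $0\ls i<l$ we have
\[
\av{r^i\dim E(M'_\mu)^{j+i}}\ls x^{-i}g_x(x)\lesssim x^{-i},
\]
with $g_x$ as in Proposition \ref{order}. So these factors contribute $O(l)$ for $x$ close to $1$.

{\it Step 3: the maps $\psi_j$.} Let $L$ be the summand of $M'\otimes F$ formed by the copies of $\Sigma^ak$ with $a\gs j$. Then $\psi_j$ is obtained by applying $E$ to $L\to M'\otimes F_{\gs j}$. By \eqref{length} and \eqref{high}, the cone $Z$ of this morphism has homology in degrees $[j-1,j+c+1]$, and
\[
\ell H(Z)\lesssim\ell H(M')\sum_{|i|\ls c}\beta_{j+i}.
\]
Up to a shift by one, the kernel and cokernel of $\psi_j$ are subquotients of $E(Z)$. Each of them therefore has a filtration with at most $\ell H(Z)$ factors $(I/J)(-a)$, where $-2\ls a-j\ls c+2$. Fix such filtrations, and let $\mathcal I_\nu$ be the list of all ideals $I$ and $J$ that occur, with repetitions. The list does not depend on $l$, $N$, or $x$, and $\av{\#\mathcal I_\nu}\lesssim1$ by \eqref{size}.

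Each $I/J$ has a filtration with factors $I$ and $\Sigma J$. We split every $I\in\mathcal I_\nu$ into the free factor $I'$ of Lemma \ref{ideals} and the error factor $I/I'$, for an integer $m_0$ that we now choose.

{\it Step 4: the choice of $m_0$.} The functions $f_x(z)=\av{\sum_{I\in\mathcal I_\nu}\delta_I(z)}$ are non-decreasing and uniformly bounded. By Helly's selection theorem they converge pointwise, along a sequence $x\to1$, to a bounded non-decreasing function $f$. Choose $z_0<1$ with $\sup f-f(z_0)<\eta$, and then $m_0$ with $1-1/P_{m_0}(z_0)<\eta$. For $z=1-1/N\gs z_0$ and $x$ far enough along the sequence, Lemma \ref{ideals} gives
\[
\Big\langle\sum_{I\in\mathcal I_\nu}|I/I'|_{\ls2N+2}\Big\rangle\lesssim P(z)\big(f_x(z)-f_x(z_0)+\eta\big)\lesssim\eta N^d.
\]

Apply Steps 2 and 3 to all factors of Step 1. The lists that occur are $\mathcal I_{\nu+l\omega}$ with $\omega\in\{0,1\}^{d+1}$, and their ideals are shifted by amounts in $l|\omega|+[-2,c+2]$. By \eqref{shift}, the bounds above persist for all shifted factors once $x$ is close to $1$. At most $d+2$ suspensions have been applied to any module. Rescaling $\eta$ completes the proof.
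\end{proof}

\section{Homology of Subalgebras of the Homotopy Lie Algebra}\label{homology}

The goal of this section is to bound the coefficients of $h_m$. We use the following observation. If $m$ is large and $l=\lfloor m/(d+2)\rfloor$, then $Y_\nu$ lies in degrees $[0,m)$, so $U_m$ acts trivially on it. Hence
\begin{equation}\label{trivial}
\HH_m(Y_\nu)=\HH_m(k)\otimes_kY_\nu,\qquad\lim_{x\to1}\av{|Y_\nu|}\gtrsim m^{d+1}.
\end{equation}
On the other hand, let $m\gs m_0$ be large and $N\gs m$. The factors in Proposition \ref{box} satisfy
\begin{align}
|\HH_m(V)|_{\gs N/2}&\lesssim_\theta r^am^de^{-\theta N/m}&&\text{if $V$ is a free factor,}\label{free}\\
|\HH_m(V)|_{\ls2N}&\lesssim(N/m)^C|V|_{\ls2N}&&\text{if $V$ is an error factor.}\label{error}
\end{align}
The first bound follows from $\HH_m(U)(z)=P/P_m$ and \eqref{tails}. The second follows from $\HH_m(V)(z)\preceq h_mV(z)$ and \eqref{dyadic}.

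\begin{prop}\label{coarse}
Let $\theta>0$. For all large $m$ and all $N\gs8m$,
\[
|h_m|_{[N/2,N]}\lesssim_\theta(N/m)^C\big(e^{-\theta N/m}+1/N\big).
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{box} with $\eta=1$ and estimate the average of $|\HH_m(Y_\nu)|_{[N/2,2N]}$ from both sides. By \eqref{trivial}--\eqref{error} we get
\[
m^{d+1}|h_m|_{[N/2,N]}\lesssim_\theta Nm^de^{-\theta N/m}+(N/m)^CN^d.\qedhere
\]
\end{proof}

This bound still allows a single coefficient of size $1/N$, which is the size of $e_N$ itself. The next result rules this out. Set
\[
A_N=1+\max_{i\ls N}ie_i.
\]
We will see later that $A_N$ is bounded. For large $q\ls N/2$ and $a\gs1$ we have
\begin{equation}\label{pointwise}
[G_q]_a\lesssim\frac{A_N}{q}e^{-a/q},\qquad[P_q]_a\lesssim\frac{A_N}{q}(N/q)^C\quad\text{if }a\ls N.
\end{equation}
Indeed, let $\sigma=-\sum_{q\ls i<2q}\ee_i\log(1-(rz)^i)$. Then $[\sigma]_a=e_a$ for $q\ls a<2q$ and $[\sigma]_a\lesssim r^{a/2}$ for $a\gs2q$. Thus $[\sigma]_a\lesssim A_Nq^{-1}e^{-a/q}$. The first bound follows from $G_q-1\preceq\sigma\exp\sigma$ and $\sigma(e^{1/q})\lesssim1$. For the second, sum over all $i\gs q$ in the definition of $\sigma$, and use $[\sigma]_a\lesssim A_N/q$ for $a\ls N$ together with $|\exp\sigma|_{\ls N}\lesssim(N/q)^C$.

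\begin{prop}\label{fine}
Let $m=m(N)$ be the power of $2$ with $\log^2N\ls N/m<2\log^2N$. Then $[h_m]_N=o(A_N/N)$ as $N\to\infty$.
\end{prop}

\begin{proof}
Fix $u\gs8$ and let $n$ be the power of $2$ with $u\ls N/n<2u$. For large $N$ set
\[
n_j=2^{-j}n,\qquad t_j=N/2+2^{-j/2}N/4\qquad(0\ls j\ls J),
\]
where $n_J=m$. We bound the image and the cokernel of $\HH_n(k)\to\HH_m(k)$ in degree $N$.

{\it Step 1: truncations.} Let $X$ be a complex of graded $U_q$-modules, bounded below in both gradings. In its minimal free resolution, let $X^{\ls t}$ be the subcomplex generated in internal degrees at most $t$, and let $X^{>t}$ be the quotient. These constructions preserve homotopies and cones of complexes of free modules, so they define exact functors on the derived category. We have $\HH_q(X^{>t})=\HH_q(X)^{>t}$. Any morphism from $X$ to a complex lying in internal degrees greater than $t$ factors through $X^{>t}$. Restricting the minimal resolution to $U_{2q}$ gives
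\begin{equation}\label{restrict}
\HH_{2q}(X)(z)\preceq G_q\cdot\HH_q(X)(z).
\end{equation}

Define exact functors $T_j$, from complexes over $U_{n_j}$ to complexes over $U_n$, by
\[
T_0X=X^{>t_0},\qquad T_jX=T_{j-1}(X^{>t_j}).
\]
Here $X^{>t_j}$ is formed over $U_{n_j}$ and then restricted to $U_{n_{j-1}}$. Put $\|X\|_j=|\HH_n(T_jX)|_{\ls2N}$. This function is subadditive on triangles and invariant under suspension. By \eqref{restrict} and \eqref{tails} there is a constant $C_1$ such that
\begin{equation}\label{crude}
\|X\|_j\ls C_1^j\,|\HH_{n_j}(X)|_{(t_j,2N]}.
\end{equation}

{\it Step 2: the test modules.} Apply Proposition \ref{box} with any $\eta>0$ and $l=\lfloor n/(d+2)\rfloor$. Note that $m\gs m_0$ for large $N$. By \eqref{crude} and \eqref{free}, the free factors contribute $O(N^Ce^{-N/m})=o(1)$ to $\av{\|Y_\nu\|_J}$.

For an error factor $V$, the triangle $V^{\ls t_j}\to V\to V^{>t_j}$ over $U_{n_j}$ gives
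\[
\|V\|_j\ls\|V\|_{j-1}+\|V^{\ls t_j}\|_{j-1}.
\]
We have $(t_{j-1}-t_j)/n_j\gs2^{j/2-1}$. Hence \eqref{crude}, \eqref{restrict}, \eqref{error}, and \eqref{tails} yield
\begin{align*}
\|V^{\ls t_j}\|_{j-1}&\ls C_1^{j-1}\,|\HH_{n_j}(V)|_{\ls t_j}\,|G_{n_j}|_{>t_{j-1}-t_j}\\
&\lesssim C_1^j(2^ju)^C\exp(-2^{j/2-1})\,|V|_{\ls2N}.
\end{align*}
The sum over $j$ converges, so $\|V\|_J\lesssim_u|V|_{\ls2N}$. Therefore
\begin{equation}\label{Ynorm}
\av{\|Y_\nu\|_J}\lesssim_u\eta N^d+o(1).
\end{equation}

{\it Step 3: the image.} Form $X=k^{>t_0}$ over $U_m$, and let $w$ be the weight of the image of $\HH_n(k)\to\HH_n(X)$ in degree $N$. The map $\HH_m(k)\to\HH_m(X)$ is bijective in degree $N$. So the image of $\HH_n(k)\to\HH_m(k)$ in that degree has weight at most $w$.

Tensor $k\to X$ with $Y_\nu$ over $k$, using the diagonal action of $U_m$. The target of the resulting morphism $Y_\nu\to X\otimes_kY_\nu$ lies in internal degrees greater than every $t_j$. Over $U_n$, this morphism therefore factors through $T_JY_\nu$. Since $U_n$ acts trivially on $Y_\nu$, it is also a direct sum of shifted copies of $k\to X$. Thus $w|Y_\nu|\ls\|Y_\nu\|_J$. As $\eta$ is arbitrary, \eqref{trivial} and \eqref{Ynorm} give $w=o(1/N)$ for fixed $u$.

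{\it Step 4: the cokernel.} Let $q=n_j$ with $j\gs1$, set $v=N/q$, and let $\mathcal P$ be the minimal resolution of $k$ over $U_q$. The surjection $k\otimes_{U_{2q}}\mathcal P\to k\otimes_{U_q}\mathcal P$ has a kernel with series $h_q(G_q-1)$. By \eqref{pointwise} and Proposition \ref{coarse}, the cokernel of $\HH_{2q}(k)\to\HH_q(k)$ in degree $N$ has weight at most
\[
[h_q(G_q-1)]_N\lesssim\frac{A_N}{q}\Big(|h_q|_{[N/2,N]}+e^{-v/2}|h_q|_{\ls N}\Big)\lesssim\frac{A_N}{N}\,v^C\Big(e^{-v/2}+\frac1N\Big).
\]
Here $2^ju\ls v\ls2\log^2N$ and $v<2^{j+1}u$. Summing over $j$ and using Step 3, we find
\[
\limsup_{N\to\infty}\frac{N[h_m]_N}{A_N}\lesssim\sum_{j\gs1}(2^ju)^Ce^{-2^{j-1}u}.
\]
The left side does not depend on $u$, and the right side tends to zero as $u\to\infty$.
\end{proof}

The last two results of this section are needed only to bound $b_i$ from below. Let $\fz$ be the center of the Lie algebra $\pi^{\gs2}$.

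\begin{prop}\label{center}
We have $|\fz|_{[m,2m)}\to0$ as $m\to\infty$.
\end{prop}

\begin{proof}
Let $\fa=\fz^{[m,2m)}$ and let $B\subseteq U_m$ be the subalgebra it generates. This is the enveloping algebra of the span of $\fa$ and the squares of its odd elements. Hence $U_m$ is free over $B$, and $\Tor^B(k,k)$ satisfies the same bound \eqref{dyadic} as $h_m$.

Set $p=d+3$ and $N=8pm$, and apply Proposition \ref{box} with $\eta=1$ and $l=\lfloor m/(d+2)\rfloor$. The free factors contribute nothing to $\Tor_p^B(k,Y_\nu)$. Since $B$ acts trivially on $Y_\nu$, we get $m^{d+1}|\Tor^B_p(k,k)|_{\ls N}\lesssim m^d$.

On the other hand, $B$ is minimally generated by $\fa$. It is free graded-commutative if $\operatorname{char}k\neq2$, and commutative otherwise. In both cases the Koszul complex shows that $\Tor_p^B(k,k)$ has independent classes indexed by the $p$-element subsets of a basis of $\fa$, in the corresponding degrees. When $|\fa|\gs pr^m$, their total weight is at least $(|\fa|-pr^m)^p/p!$. The result follows.
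\end{proof}

\begin{lemma}\label{adjacent}
For $i\gs3$ we have $\ee_i\ls C\ee_{i+1}+\dim_k\fz^i$.
\end{lemma}

\begin{proof}
We may assume that $R$ is complete, with minimal regular presentation $S\to R$. For $t\gg0$ and $R'=R/\fm^t$, the map $\Ext_{R'}(k,k)\to\Ext_R(k,k)$ is surjective (cf.\ \cite{Le,Av78}). By the Poincar\'e--Birkhoff--Witt theorem, so is the map of homotopy Lie algebras. Lift $R\to R'$ to a morphism $\phi\colon S[X]\to S[X']$ of minimal models. The space $\pi^{n+1}$ is naturally dual to $kX_n$, and the bracket on $\pi^{\gs2}$ is dual to the quadratic part of the differential of $k[X]=k\otimes_SS[X]$ (cf.\ \cite{Av84,Br}). Thus the linear part $kX\to kX'$ of $\phi$ is injective.

The $S$-linear chain derivations $S[X]\to R'$ of degree $-n$ form the kernel of an $R'$-linear map $R'^{X_n}\to R'^{X_{n+1}}$. Their reductions in $k^{X_n}=\pi^{n+1}$ form a subspace of codimension at most $\ell(R')\ee_{n+2}$. It suffices to show that each reduction $\xi$ is central.

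Lift the derivation along the surjective quasi-isomorphism $S[X']\to R'$, and reduce it to a chain $\phi$-derivation $\vartheta\colon k[X]\to k[X']$. For $y\in X$ the element $\vartheta(\partial y)=\pm\partial\vartheta(y)$ has no linear part, by minimality. This linear part is obtained by contracting the quadratic part of $\partial y$ with $\xi$ and applying $kX\to kX'$. So all these contractions vanish, which means that $\xi\in\fz$.
\end{proof}

\section{Asymptotic Growth of Deviations}\label{asymptotic}

We now construct a substitute for the dominant poles of $P$. Let $Q_m$ be the polynomial obtained by truncating $1/P_m$ after degree $D_m=\lfloor m\log m/100\rfloor$, and set $\Delta_m=1/P_m-Q_m$. Apply Proposition \ref{coarse} with $\theta=200$ on dyadic intervals, and use \eqref{majorant} and \eqref{dyadic}. For large $m$ we obtain
\begin{equation}\label{Qbounds}
\sum_a|[Q_m]_a|\,e^{8a/m}\lesssim1,\qquad|\Delta_m|_{\ls3m\log^2m}\lesssim\frac{(\log m)^C}{m}.
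\end{equation}

\begin{prop}\label{roots}
There are $\alpha>0$ and complex numbers $\zeta_1,\ldots,\zeta_s$ of modulus one such that, for all large powers $m$ of $2$, the roots of $Q_m$ in the disc $|z|<e^{1/m}$, listed with multiplicity, are $\zeta_j^{-1}+O(m^{-1-\alpha})$ for $1\ls j\ls s$.
\end{prop}

\begin{proof}
The series $Q_mP_m-1$ and $Q_{2m}-Q_mG_m$ have no terms of degree at most $D_m$. By \eqref{dyadic}, \eqref{tails}, and \eqref{Qbounds}, they converge absolutely, with bounded sums, at $e^{-1/(2m)}$ and $e^{4/m}$ respectively. Also $P_m(e^{-1/(2m)})\lesssim1$. Hence, for large $m$,
\begin{align}
|Q_m(z)|&\gtrsim1&&\text{for }|z|\ls e^{-1/m},\label{inside}\\
|Q_{2m}(z)-Q_m(z)G_m(z)|&\lesssim m^{-1/50}&&\text{for }|z|\ls e^{2/m}.\label{close}
\end{align}
Since $|G_m|\gtrsim1$ on the latter disc, we can choose a constant $C_2$ such that $|Q_{2m}-Q_mG_m|<|Q_mG_m|$ at all its points where $|Q_m|\gs C_2m^{-1/50}$. Set
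\[
\Omega=\{z:\ |z|<e^{2/m},\ |Q_m(z)|<C_2m^{-1/50}\}.
\]

Let $z_0$ be a root of $Q_{2m}$ with $|z_0|<e^{1/(2m)}$. Then $z_0\in\Omega$, so $|z_0|>e^{-1/m}$ and $z_0$ is within $2/m$ of $z_1=e^{-1/m}z_0/|z_0|$. On the disc of radius $8/m$ about $z_1$ we have $|Q_m|\lesssim1$, while $|Q_m(z_1)|\gtrsim1$. By Jensen's formula, the concentric disc of radius $6/m$ contains at most $C_3$ roots of $Q_m$, for a constant $C_3$. Divide by their Blaschke factors and apply Harnack's inequality. This gives
\[
|Q_m(z)|\gtrsim\prod_ym|z-y|\qquad\text{for }|z-z_1|\ls4/m,
\]
where $y$ runs over those roots. So this part of $\Omega$ is covered by at most $C_3$ discs of radius $O(m^{-1-\alpha})$, with $\alpha=1/(50C_3)$.

The component of $\Omega$ containing $z_0$ therefore has diameter $O(m^{-1-\alpha})$, and its closure lies in $|z|<e^{1/m}$. By Rouch\'e's theorem, $Q_m$ and $Q_{2m}$ have the same number of roots in it. We obtain an injection from the multiset of roots of $Q_{2m}$ in $|z|<e^{1/(2m)}$ to that of $Q_m$ in $|z|<e^{1/m}$, which moves each root by $O(m^{-1-\alpha})$.

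These multisets are finite, so along the powers of $2$ the injections are eventually bijections. The roots then converge at the stated rate, and their limits have modulus one by \eqref{inside}.
\end{proof}

We are ready to prove the main result.

\begin{thm}\label{main}
Let $(R,\fm,k)$ be a Noetherian local ring that is not a complete intersection, and let $1/\rho$ be the radius of convergence of $P^R_k(z)$. There are complex numbers $\zeta_1,\ldots,\zeta_s$ of modulus one such that the numbers $b_i=\zeta_1^i+\cdots+\zeta_s^i$ are real, $\inf_ib_i>0$, and
\[
\ee_i(R)\sim\frac{b_i\rho^i}{i}.
\]
If $d$ is the number of $\zeta_j$ equal to $1$, then $P^R_k(z)\sim\gamma(1-\rho z)^{-d}$ for some $\gamma>0$ as $z$ increases to $1/\rho$. Every other value occurs fewer than $d$ times among the $\zeta_j$.
\end{thm}

\begin{proof}
Let $N$ be large and let $m$ be as in Proposition \ref{fine}. We compare the coefficients of $z^N$ in the formal identity
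\[
\log P_m=-\log Q_m+\log(1-\Delta_mP_m).
\]
On the left the coefficient is $e_N+O(r^{N/2}\log N)$, by \eqref{product} and \eqref{dyadic}.

Next, $N[-\log Q_m]_N=\sum y^{-N}$, where $y$ runs over all roots of $Q_m$. The roots with $|y|\gs e^{1/m}$ contribute at most $D_me^{-N/m}=o(1)$. Since $Nm^{-1-\alpha}\to0$, Proposition \ref{roots} shows that the others contribute $b_N+o(1)$.

Finally, $|\Delta_mP_m|_{\ls N}\lesssim(\log N)^C/N$ by \eqref{Qbounds} and \eqref{dyadic}. Together with \eqref{pointwise} this gives
\[
[\log(1-\Delta_mP_m)]_N=-[\Delta_m]_N+O\big(A_N(\log N)^C/N^2\big).
\]
By Proposition \ref{fine} we have $|[\Delta_m]_N|\ls[h_m]_N=o(A_N/N)$. Altogether $Ne_N=b_N+o(A_N)$. As $|b_N|\ls s$, this forces $A_N$ to be bounded. Thus
\begin{equation}\label{formula}
ie_i=b_i+o(1).
\end{equation}
The sequence $b_i$ is almost periodic, so each of its terms is a limit of later terms. Hence all $b_i$ are real and non-negative. If $|\zeta|=1$ and $\zeta$ occurs $d_\zeta$ times among the $\zeta_j$, then \eqref{formula} gives
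\[
\log|P(\zeta^{-1}z)|=(d_\zeta+o(1))\log\frac1{1-z}\qquad\text{as }z\to1^-.
\]
In particular, $d_1$ is the integer $d$ of Proposition \ref{order}.

It remains to bound $b_i$ from below. By Lemma \ref{adjacent} and \eqref{formula} there is a constant $C_4\gs1$ such that
\[
b_i-C_4b_{i+1}\ls ir^i\dim_k\fz^i+o(1).
\]
By Proposition \ref{center}, the non-negative almost periodic sequence $\max(b_i-C_4b_{i+1},0)$ has mean zero. It therefore vanishes for all $i\in\mathbb Z$. The averages of $q$ consecutive terms $b_i$ tend to $d\gs1$ uniformly as $q\to\infty$. So, for some $q$, any $q$ consecutive terms include one that is at least $1/2$. It follows that $b_i\gs b:=C_4^{-q}/2$ for all $i$, and \eqref{formula} gives the asymptotic equality. For $\zeta\neq1$, the number $d_\zeta$ is the mean of $(b_i-b)\zeta^{-i}$, so $d_\zeta\ls d-b<d$.
\end{proof}

\begin{cor}\label{simple}
Let $R$ be a Noetherian local ring that is not a complete intersection. If $(1-\rho z)P^R_k(z)$ is bounded on $(0,1/\rho)$, for instance if $\beta_i=O(\rho^i)$, then $\ee_i(R)\sim\rho^i/i$. In particular, $\ee_{i+1}(R)>\ee_i(R)$ for all large $i$.
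\end{cor}

\begin{proof}
Here $d=1$, so $s=1$ and $\zeta_1=1$.
\end{proof}

Golod rings that are not complete intersections satisfy this hypothesis, because the usual denominator of their Poincar\'e series has negative derivative on $(0,\infty)$. Thus the corollary contains the theorem of \cite{BDGMS} on Golod rings.

We turn to topology. A simply connected finite CW complex $X$ is {\bf rationally hyperbolic} if $\pi_*(X)\otimes\QQ$ is infinite-dimensional. The series $\sum_i\dim H_i(\Omega X;\QQ)z^i$ then has radius of convergence $1/\rho$ with $1<\rho<\infty$ (cf.\ \cite[Section 33]{FHT01}).

\begin{thm}\label{spaces}
Let $X$ be a rationally hyperbolic finite complex. There are complex numbers $\zeta_1=1,\zeta_2,\ldots,\zeta_s$ of modulus one such that
\[
\rank\pi_{i+1}(X)=\big(\zeta_1^i+\cdots+\zeta_s^i+o(1)\big)\frac{\rho^i}{i}.
\]
\end{thm}

\begin{proof}
We use standard facts from \cite{FHT01}. Truncating the minimal Sullivan model of $X$ gives a finite-dimensional commutative cochain algebra model $A$ with $A^0=\QQ$ and $A^1=0$. Set $k=\QQ$. The algebra $U=\Ext_A(k,k)\cong H_*(\Omega X;\QQ)$ is the enveloping algebra of $\pi_*(\Omega X)\otimes\QQ$, so its Hilbert series is \eqref{product} with $\ee_i=\rank\pi_{i+1}(X)$.

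Replace $R$-complexes by DG $A$-modules, read all their degrees as cohomological degrees, and let $\Sigma$ raise these degrees by one. Take $K=A$ and let $c$ be the top degree of $A$. Let $F$ be the minimal semifree resolution of $k$. Since $A^1=0$, its differential lowers the degree of basis elements. Hence the basis elements of degree less than $j$ span a DG submodule $F_{<j}$. This defines $F_{\gs j}$ and $F_{[j,j+l)}$, and gives \eqref{length} and \eqref{high} for these modules. Since $A$ is connected, soft truncations $M\to M'$ exist, and a DG module with finite-dimensional cohomology has a filtration with $\dim H^a(M)$ factors $\Sigma^ak$ for each $a$. Also, $M\otimes F\simeq M\otimes k$ is a sum of suspensions of $k$.

These are the only properties of $R$-complexes used to prove \eqref{formula}, a proof that does not involve Lemma \ref{adjacent}. The one difference is that connecting maps now have the opposite degree. In Lemma \ref{lipschitz} this replaces $\lambda(z)$ by $rz$, with the same conclusion. The degree ranges in Step 3 of Proposition \ref{box} allow for either sign. Thus \eqref{formula} holds, with $d_1=d\gs1$.
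\end{proof}

\begin{example}
Every value of $d$ occurs. The $d$-th tensor power of $k[x,y]/(x,y)^2$ has Poincar\'e series $(1-2z)^{-d}$, so $b_i=d$. For spaces, $b_i$ can take several non-zero values. Let $X$ be the product of $S^3\vee S^3$ with a wedge of four copies of $S^5$. Its loop space has Poincar\'e series $(1-2z^2)^{-1}(1-4z^4)^{-1}$. Here $\rho=\sqrt2$, and $b_i=6,0,2,0$ for $i\equiv0,1,2,3\pmod4$.
\end{example}

We know of no such example among rings, which leads to the following question.

\begin{question}
In Theorem \ref{main}, are all the $\zeta_j$ equal to $1$ also when $d\gs2$?
\end{question}

A positive answer would give $\ee_i(R)\sim d\rho^i/i$, and hence eventual monotonicity of the deviations, for every local ring that is not a complete intersection.

\end{document}
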